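# Gaussian noise is complete for pure differential privacy, and Laplace composition is not

Claude

*Autonomous unpublished manuscript*

## Abstract

Steinke asked whether noisy answers to low-sensitivity queries can replace the exponential mechanism. We prove that with Gaussian noise they can. Every ε-differentially private mechanism can be sampled exactly, apart from a data-independent failure probability β, by Gaussian queries of total zCDP cost O(ε² log(1/β)). The cost does not depend on the number of possible outputs.

For selection among d candidates we obtain the optimal expected error O(log d/√ρ), and we determine the optimal error for every number of rounds. For Laplace noise under basic composition with budget η, the optimal error is Θ(log d · log log d/η), so the exponential mechanism cannot be matched. The algorithms apply Pagh and Thorup's analysis of Private CountSketch to a nonlinear sketch built from maxima.

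## 1. Problem and results

### The model

Datasets x form a connected graph under a neighbour relation. The *sensitivity* of a function is its largest change between neighbours.

An algorithm accesses x only through adaptive queries. It chooses a function f of sensitivity at most 1 and a scale σ, and receives f(x)+σξ with fresh noise ξ.

- In the **Gaussian model**, ξ is standard normal and the query costs 1/(2σ²). The budget is ρ. This is zCDP accounting [BS16].
- In the **Laplace model**, ξ has density e^{−|t|}/2 and the query costs 1/σ. The budget is η. This is basic composition.

Every execution must halt within budget. Our algorithms use only scalar queries. Unless stated otherwise, our lower bounds also allow vector queries with independent noise in each coordinate, using ℓ₂-sensitivity in the Gaussian model and ℓ₁-sensitivity in the Laplace model. A *round* is a batch of queries chosen before any of its answers is seen.

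In *selection* we are given scores u₁,…,u_d of sensitivity 1. The error of an output y is max_z u_z(x)−u_y(x). The exponential mechanism [MT07] picks y with probability proportional to e^{εu_y(x)}. Its expected error is at most (ln d)/ε, and

$$\Pr[\text{error}>\ln(d/\beta)/\varepsilon]\le\beta. \tag{1}$$

Throughout, c and C denote positive absolute constants, and d is at least a sufficiently large constant.

### Previous work

Steinke [Ste25] asked whether expected error O(log d/√ρ) is possible in the Gaussian model. His binary tree algorithm gives O(log^{3/2} d/√ρ), and O(log² d/η) with Laplace noise.

The best previous Gaussian bound, due to Leeman and Manurangsi [LM26], is O(log d·(log log d)^{11}/√ρ). They leave three problems open:

1. Remove the log log factors.
2. Improve on log² d in the Laplace model.
3. Handle infinite candidate sets.

Asi et al. [AFN+26] prove a polynomial lower bound when queries must be sums over records. That is a more restrictive model.

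### New results

We settle all three problems. The first theorem concerns mechanisms of the form

$$P_x(dy)\propto e^{u_y(x)}\,\nu(dy),\qquad\text{where each }u_y\text{ has sensitivity at most }\varepsilon. \tag{2}$$

Taking u to be a log-density shows that (2) includes every ε-DP mechanism that has a finite range or countably many possible datasets.

**Theorem 1 (simulation).** Let P be as in (2), and let 0<β≤1/4.

- **(a)** Suppose the range is finite, or the dataset graph has finite diameter (as for datasets of n records). There is a Gaussian algorithm with budget O(ε² log(1/β)) whose output law is exactly (1−β′)P_x+β′δ_⊥. Here β′≤β does not depend on x.
- **(b)** For a range of size d, the worst-case Gaussian budget needed to sample P_x within total variation distance β is Θ(ε² log min{d,1/β}).

**Theorem 2 (selection).** The optimal worst-case error is as follows, up to absolute constants. The success probability is 2/3 unless stated otherwise.

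| | Model | Optimal error |
|---|---|---|
| (a) | Gaussian | (log d)/√ρ |
| (b) | Gaussian, success probability 1−β, for 1/d≤β≤1/3 | log d·√(log(1/β)/ρ) |
| (c) | Gaussian, r≥1 rounds | (log d)^{1+1/(2^{r+1}−2)}/√ρ |
| (d) | Laplace | (log d·log log d)/η |
| (e) | Laplace, k scalar queries all of scale k/η, for the best k | (log d)^{3/2}/(η√(log log d)) |

Parts (a) and (d) also hold for expected error.

**Scope of the lower bounds.** The upper bounds hold for all budgets and all neighbour relations. The lower bounds hold for counting scores on records in {0,1}^d, with the usual neighbour relation, whenever the relevant parameter (ε, √ρ or η) is at most c/log d. Section 6.6 treats larger budgets.

By (c), one round gives Θ(log^{3/2} d/√ρ), and log₂ log log d ± O(1) rounds are necessary and sufficient for optimal error.

By (d), Laplace noise, basic composition and post-processing together cannot match the exponential mechanism. Report-noisy-max does not contradict this, because its privacy guarantee does not come from composition.

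### The idea

Pagh and Thorup [PT22] showed that, for a fixed privacy cost, the noise in the median estimator of Private CountSketch does not grow with the number of repetitions. Each repetition may be far noisier than the final estimate. Their proof uses only two properties of the errors: they are symmetric, and they have some probability of being small.

This argument does not need the sketch to be linear. We use it to identify a winner that leads b competitors by a gap g, in one round and at Gaussian cost O((log b)/g²).

After a Gumbel perturbation of the scores, learning L random hash bits of the winner creates a gap of order L among the surviving candidates. The next L′ bits then cost O(L′/L²) with Gaussian noise and O(L′/L) with Laplace noise. When L doubles in each round, the Gaussian costs sum to a constant and the Laplace costs sum to O(log log d). The lower bounds show that information cannot grow faster than this.

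Differences of maxima were used as queries in [Ste25], and subsampling to create a gap appears in [LM26].

## 2. A Private CountSketch of the maximum

We use the median bound of Minton and Price [MP14], as [PT22] does. Let k be odd, and let C₁,…,C_k be independent symmetric variables with Pr[|C_i|≤γ]≥p. Then

$$\Pr[\,|\operatorname{median}_i C_i|>\gamma\,]\le 2e^{-kp^2/2}. \tag{3}$$

This follows from Hoeffding's inequality, since each one-sided tail has probability at most (1−p)/2.

**Lemma 3.** Let V₁,…,V_b have sensitivity ε. Let s≥g>0 and 0<δ≤1/2. In either model there is a one-round procedure that makes

$$k=O\big((s/g)^2\ln(b/\delta)\big)$$

queries of scale s/(2ε) and always returns an index. If V_{z*}(x)≥V_z(x)+g for all z≠z*, it returns z* with probability at least 1−δ.

*Proof.* Choose independent uniform signs ζ_i(z) for i≤k and z≤b. With max ∅=−∞, define

$$a_i(x)=\operatorname{clip}_{[-g,g]}\Big(\max_{\zeta_i(z)=1}V_z(x)-\max_{\zeta_i(z)=-1}V_z(x)\Big).$$

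This function has sensitivity at most 2ε on all datasets, whether or not there is a gap. Querying a_i/(2ε) and rescaling gives A_i=a_i(x)+sξ_i. Return a z that maximizes median_i ζ_i(z)A_i.

If the gap is present, then a_i(x)=gζ_i(z*). So the answers form a Private CountSketch, with one bucket per row, of the vector g·e_{z*}.

Fix z. The errors ζ_i(z)A_i−g·1[z=z*] are independent over i. Each is distributed as sξ plus an independent symmetric variable bounded by g. Both noise densities are at least 1/8 on [−4/3,4/3]. Hence each error is symmetric and lies in [−g/3,g/3] with probability at least g/(12s).

By (3), all b medians have error at most g/3, except with probability 2b·exp(−kg²/(288s²)). When they do, z* is returned. ∎

The Gaussian cost of the procedure is O(ε² ln(b/δ)/g²), whatever the noise level s. With s=g, its Laplace cost is O(ε ln(b/δ)/g).

## 3. Finding the winner of a Gumbel race

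Consider (2) on [d] with counting measure. (On a finite range, other base measures can be absorbed into the scores.) Draw independent variables E_y∼Exp(1), and put

$$v_y(x)=u_y(x)-\ln E_y,\qquad Y=\arg\max_y v_y(x).$$

The algorithm knows E. Given E, each v_y has sensitivity ε. Write p_y=P_x(y). Part (i) below is the standard Gumbel-max identity.

**Lemma 4.** For every y, every S⊆[d]∖{y} and every g≥0:

- (i) Pr[Y=y]=p_y.
- (ii) Pr[max_{z∈S}v_z>v_y−g | Y=y] ≤ (e^g−1)Σ_{z∈S}p_z.
- (iii) Pr[max_z v_z−v_y≤g] ≤ e^g p_y.

*Proof.* The variables T_z=E_z/p_z are independent exponentials with rates p_z, and Y minimizes T_z. This gives (i).

Given Y=y, the minimum T_y is Exp(1). Given also T_y=t, the variables T_z−t for z≠y are exponential with rates p_z. The event v_z>v_y−g says T_z<e^g t, which has conditional probability at most p_z(e^g−1)t. Sum over S and average over t to get (ii).

The probability in (iii) equals e^g p_y/(e^g p_y+1−p_y), and the denominator is at least 1. ∎

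A *schedule* is a sequence L₀,…,L_r with

$$L_0=1,\qquad L_1\ge10,\qquad L_j\ge2L_{j-1},\qquad L_r\ge\ln d.$$

Put b_j=⌈e^{L_j}⌉, g_j=L_{j−1}/100 and δ_j=e^{−L_j}. For j<r, let h_j:[d]→[b_j] be independent uniformly random functions. Let h_r be the identity on [d].

**Algorithm SEARCH.** Start with S₀=[d]. In round j=1,…,r:

1. Split S_{j−1} into its nonempty classes under h_j.
2. Give each class the score max v_z over its members. This score has sensitivity ε.
3. Run Lemma 3 with gap g_j, failure probability δ_j and s=g_j. Let S_j be the class returned.

Output the single element of S_r.

**Lemma 5.** For every y, Pr[SEARCH outputs y | Y=y]≥0.98. The Gaussian and Laplace costs are, respectively,

$$O\Big(\varepsilon^2\sum_{j=1}^r\frac{L_j}{L_{j-1}^2}\Big)\qquad\text{and}\qquad O\Big(\varepsilon\sum_{j=1}^r\frac{L_j}{L_{j-1}}\Big). \tag{4}$$

*Proof.* The costs follow from Lemma 3, since ln(b_j/δ_j)=O(L_j).

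Condition on Y=y. The hash functions are independent of this event. Define

$$S_j^*=\{z: h_i(z)=h_i(y)\text{ for all }i\le j\}.$$

Let G_j be the event that y leads every other member of S*_{j−1} by at least g_j.

By Lemma 4(ii), G₁ fails with probability at most e^{0.01}−1. For j≥2, each z≠y lies in S*_{j−1} with probability at most 1/b_{j−1}. So G_j fails with probability at most e^{g_j}/b_{j−1}≤e^{−0.99L_{j−1}}.

Now fix E and hash functions for which every G_j holds. If S_{j−1}=S*_{j−1}, then the class of y leads by g_j, so S_j=S*_j except with probability δ_j.

Since L_j≥10j, the total failure probability is at most

$$e^{0.01}-1+2\sum_{j\ge1}e^{-9.9j}<0.02.\qquad∎$$

The *doubling schedule* is L_j=10·2^{j−1} for j≥1, stopped once L_j≥ln d. Its Gaussian cost is **O(ε²)** and its Laplace cost is **O(ε log log d)**.

Steinke's formulation gives all Gaussian queries the same noise scale. Lemma 3 allows this at no extra cost, by taking s=g_r in every round. Our other Gaussian queries can be converted by repetition and averaging, at a factor 2 in the budget [LM26, Appendix A].

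## 4. Exact simulation

**Lemma 6 (coins).** Suppose a(x)∈(0,1) and ln(a/(1−a)) has sensitivity at most γ. One query yields a bit that equals 1 with probability exactly a(x). It costs 2γ² in the Gaussian model and 2γ in the Laplace model. The hypothesis holds in particular if a≤1/2 and ln a has sensitivity at most γ/2.

*Proof.* Let Φ be the distribution function of ξ. Both noises satisfy Φ′≥½min{Φ,1−Φ}. So ln(Φ/(1−Φ)) has derivative at least 1/2, and Φ^{−1}(a(x)) has sensitivity at most 2γ.

One query of scale 1/(2γ) therefore reveals Φ^{−1}(a(x))+ξ, which is positive with probability a(x).

For the last claim, the derivative of ln(a/(1−a)) with respect to ln a is 1/(1−a)≤2. ∎

Lemma 6 lets us sample P_x on [d] exactly, one binary digit at a time, because each conditional log-odds has sensitivity at most 2ε. This *bitwise sampler* costs O(ε² log d) in the Gaussian model and O(ε log d) in the Laplace model. Together with Theorem 1(a), it gives the upper bound in Theorem 1(b).

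### Proof of Theorem 1(a) for finite ranges

We correct SEARCH by two rejection steps. Use the doubling schedule, and let ρ₀=O(ε²) bound its cost. Let K_x(y|E) be the probability that SEARCH outputs y given E.

For neighbours x and x′ and fixed E, the two transcript laws have KL divergence at most ρ₀, by the chain rule. Pinsker's inequality gives

$$|K_x(y|E)-K_{x'}(y|E)|\le\sqrt{\rho_0}. \tag{5}$$

**First coin.** Keep the output y with probability

$$\psi_x(y,E)=\tfrac12\exp\big(-2(\max_z v_z(x)-v_y(x))\big).$$

The logarithm of ψ has sensitivity at most 4ε, so this coin costs O(ε²).

The probability that y is output and kept is m_x(y)=𝔼[K_x(y|E)ψ_x(y,E)]. By Lemma 4(iii),

$$\mathbb E\,\psi_x(y,E)\le\tfrac12\int_0^\infty 2e^{-2g}\,e^gP_x(y)\,dg=P_x(y). \tag{6}$$

On the event Y=y we have ψ=1/2. So Lemma 5 and (6) give

$$P_x(y)/3\le m_x(y)\le P_x(y). \tag{7}$$

Combining (5), (6) and (7),

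$$m_{x'}(y)\le e^{4\varepsilon}\big(m_x(y)+\sqrt{\rho_0}\,P_x(y)\big)\le e^{4\varepsilon}(1+3\sqrt{\rho_0})\,m_x(y).$$

Thus ln m_x(y) has sensitivity O(ε). The function x↦m_x(y) is determined by the public scores, so it may be used in a query.

**Second coin.** Keep y with probability P_x(y)/(6m_x(y)). This is at most 1/2 by (7). Its logarithm has sensitivity O(ε), because ln P_x(y) has sensitivity at most 2ε.

One trial costs O(ε²) and returns each y with probability exactly P_x(y)/6. Run O(log(1/β)) independent trials and return the first surviving output, or ⊥ if there is none. ∎

### Proof of Theorem 1(a) for arbitrary ranges

We use importance resampling and one more coin. Let the dataset graph have diameter n. Fix a dataset x₀, and let φ_x=dP_x/dP_{x₀} be the density given by (2). Then ln φ_x(y) has sensitivity at most 2ε, and φ_x(y)≤N:=⌈e^{2εn}⌉.

Draw Y₁,…,Y_N independently from P_{x₀}. Run one finite trial on [N] with scores ln φ_x(Y_i), and take the selected Y_i. The cost is O(ε²), independent of N. By symmetry, the result has sub-probability density φ_x(y)W_x(y)/6 with respect to P_{x₀}, where

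$$W_x(y)=\mathbb E\,\frac{N}{\varphi_x(y)+\sum_{i=2}^N\varphi_x(Y_i)}\ \ge\ \frac{N}{\varphi_x(y)+N-1}\ \ge\ \frac12.$$

The first inequality is Jensen's.

The function ln W_x(y) has sensitivity at most 2ε. Use Lemma 6 to keep y with probability 1/(4W_x(y)). The surviving output has sub-probability law exactly P_x/24. Repeat as before. ∎

## 5. Upper bounds for selection

We apply the preceding algorithms to the scores εu_y. By Lemma 5 and (1), SEARCH has error at most ln(20d)/ε with probability at least 0.9.

**Parts (a) and (d).** Use the doubling schedule, with ε=c√ρ or ε=cη/ln ln d respectively.

**Part (b).** Use Theorem 1(a) with failure probability β/2 and ε=c√(ρ/ln(1/β)). Then apply (1) with β/2.

**Part (c).** Let A=max{5,(ln d)^{1/(2^r−1)}} and L_j=2^jA^{2^j−1}. This is a schedule, and L_j/L_{j−1}²=4A·2^{−j}. By (4) the cost is O(ε²A). Take ε=c√(ρ/A).

**Part (e).** Let k=⌈50 ln d/ln ln d⌉ and ε=cη/√k. The prescribed scale k/η corresponds to s=2c√k in Lemma 3, which is far larger than the early gaps.

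Follow the doubling schedule up to the first L_{r−1}≥k^{0.6}, and put L_r=max{2L_{r−1},ln d}. In rounds j<r, run Lemma 3 with this s and with gap min{g_j,s}. For small c, these rounds use

$$O\Big(\sum_{j<r}L_j(1+s^2/g_j^2)\Big)=O(k^{0.6}+c^2k)\le k/2$$

queries. By the proof of Lemma 5, with probability at least 0.98 the winner Y lies in S_{r−1} and leads it by g=g_r≥k^{0.6}/100.

Replace the last round as follows. Write candidates in base B=⌊k^{1/20}⌋, which takes at most k/2 digits. For each digit position, query the following function divided by 2ε:

$$\max_{z\in S_{r-1}}\big(v_z+g\cdot\mathrm{digit}(z)/B\big)-\max_{z\in S_{r-1}}v_z.$$

It has sensitivity at most 2ε, and it equals g·digit(Y)/B when the gap is present. Rounding recovers the digit except with probability e^{−g/(2Bs)}=e^{−Ω(k^{1/20})}. So we find Y with probability at least 0.98−o(1), and (1) gives error O(√k·ln d/η).

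**Expected error in (a) and (d).** In the Gaussian model let τ=1/√ρ and α=τ ln d. In the Laplace model let τ=1/η and α=τ ln d·ln ln d. Put m=⌈ln ln d⌉+1.

Generate independent candidates y₁,…,y_m, giving y_i a 2^{−i−1} share of the budget.

- For i<m use SEARCH. Call y_i *good* if its error is at most C2^iα. This has probability at least 0.9.
- For i=m use the bitwise sampler. Its expected error is at most C2^mτ ln² d.

Query each u_{y_i} at scale σ_i=2^{i+1}τ. These queries fit in the remaining half of the budget. Output the candidate that maximizes its noisy score minus iσ_i.

Let J be the first good index, or m if there is none. Then

$$u_{\rm output}\ \ge\ u_{y_J}+\sigma_J\xi_J-J\sigma_J-\sum_i\sigma_i(\xi_i-i)_+.$$

The index J is independent of the noises ξ_i, and Pr[J=i]≤10^{1−i}. The event J=m is independent of y_m. Both noises satisfy 𝔼(ξ−i)₊≤e^{−i}. So the expected error is at most

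$$C\alpha\sum_{i<m}10^{1-i}2^i+C\,10^{1-m}2^m\tau\ln^2d+\sum_i\big(10^{1-i}i+e^{-i}\big)\sigma_i=O(\alpha).\qquad∎$$

## 6. Lower bounds

### 6.1 A hard distribution

Let w∈ℝ^d have independent coordinates with density e^{−|t|/λ}/(2λ). We use two published facts about this law.

- **Poincaré inequality and concentration** (see [BL97]). Every Lipschitz function G satisfies Var G≤4λ²𝔼‖∇G‖₂². If G is 1-Lipschitz for ℓ₂, then 𝔼exp(|G−𝔼G|/(Cλ))≤2.
- **Talagrand's transport inequality** [Tal96]. Any law at KL divergence D from this one can be coupled with it so that the difference Δ satisfies 𝔼Σ_y min{|Δ_y|/λ, Δ_y²/λ²}≤CD.

Assume λ≥ln d and put n=⌈4λ ln d⌉, so that n≤5λ ln d≤5λ². Let

$$\theta_y=\tfrac12+\operatorname{clip}_{[-1/4,\,1/4]}(w_y/n).$$

Given w, draw independent bits x_{ty}∼Bernoulli(θ_y) for t≤n and y≤d. The rows are the records, and the scores are u_y(x)=Σ_t x_{ty}.

Let μ be the law of (w,x), and write c_f=𝔼_μ f for a query f. Call y *successful* if its error is at most (λ/4)ln d. For a vector z, let H(z)=Σ_j min{|z_j|,z_j²}.

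**Lemma 7.** There is Λ=Cλ such that the following hold.

- (i) Each fixed y is successful with μ-probability at most d^{−1/4}.
- (ii) If f has ℓ₂-sensitivity 1, then 𝔼_μ exp(‖f(x)−c_f‖₂/Λ)≤2. In particular, 𝔼_μ‖f(x)−c_f‖₂²≤2Λ².
- (iii) If f has ℓ₁-sensitivity 1, then for every law π of (w,x) and every t>0,

$$\mathbb E_\pi H\big(t(f(x)-c_f)\big)\le(e^{\Lambda t}-1)\big(1+\mathrm{KL}(\pi\|\mu)\big).$$

*Proof of (i).* Except with probability exp(−d^{1/4}/2), some w_z is at least (3/4)λ ln d. By Hoeffding's inequality, every u_z is within (λ/8)ln d of nθ_z, except with probability 2d·exp(−(ln d)²/160).

On these two events, a successful y must have w_y≥(λ/4)ln d. That has probability d^{−1/4}/2. For large d the three probabilities sum to at most d^{−1/4}.

*Proof of (ii).* Put F(w)=𝔼[f(x)|w] and R=‖f(x)−F(w)‖₂.

Given w, the Efron–Stein inequality gives 𝔼R²≤n. Changing one record changes R by at most 1. So McDiarmid's inequality gives

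$$\mathbb E_\mu\exp\big(R^2/(C\lambda^2)\big)\le2. \tag{8}$$

Next let χ_{ty}=(x_{ty}−θ_y)/√(θ_y(1−θ_y)). Differentiating the product measure gives

$$\frac{\partial F}{\partial\theta_y}=\frac{1}{\sqrt{\theta_y(1-\theta_y)}}\sum_{t=1}^n\mathbb E[f\chi_{ty}\mid w].$$

Let f^{(t)} be f evaluated with record t replaced by the zero record. Then 𝔼[f^{(t)}χ_{ty}|w]=0 and ‖f−f^{(t)}‖₂≤1. The χ_{ty} are orthonormal, so Bessel's inequality gives, for each t,

$$\sum_y\big\|\mathbb E[f\chi_{ty}\mid w]\big\|_2^2\le1.$$

Since θ_y(1−θ_y)≥3/16 and |∂θ_y/∂w_y|≤1/n, the Jacobian of F with respect to w has Frobenius norm at most 3 almost everywhere. Hence F is 3-Lipschitz from ℓ₂ to ℓ₂. Applying the Poincaré inequality to each coordinate gives

$$\mathbb E_\mu\|F(w)-c_f\|_2^2\le36\lambda^2. \tag{9}$$

Now apply concentration to the 3-Lipschitz function ‖F(w)−c_f‖₂, whose mean is at most 6λ. Combining this with (8) and the triangle inequality proves (ii).

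*Proof of (iii).* The function f also has ℓ₂-sensitivity 1, so the estimates above apply.

In addition, F is 1-Lipschitz from ℓ₁ to ℓ₁. Indeed, the datasets generated from w and w′ can be coupled so that the expected number of differing records is at most ‖w−w′‖₁.

Let D=KL(π‖μ), which we may assume is finite. The w-marginal of π has divergence at most D from the prior. Use Talagrand's inequality to couple it with a prior sample w′.

Write w−w′=a+b, where a keeps the coordinates of magnitude above λ and b keeps the rest. Then 𝔼‖a‖₁≤CλD and 𝔼‖b‖₂²≤Cλ²D. Decompose

$$f(x)-c_f=[f(x)-F(w)]+[F(w)-F(w'+b)]+[F(w'+b)-F(w')]+[F(w')-c_f].$$

The four terms are bounded as follows.

1. The first has expected squared ℓ₂ norm at most Cλ²(1+D). This follows from (8) and the inequality 𝔼_π G≤D+ln 𝔼_μ e^G.
2. The second has expected ℓ₁ norm at most CλD.
3. The third has expected squared ℓ₂ norm at most Cλ²D.
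4. The fourth has expected squared ℓ₂ norm at most 36λ², by (9).

The value of H on a sum of four vectors is at most 16 times the sum of its four values. Also H(z)≤min{‖z‖₁,‖z‖₂²}. So the left side of (iii) is at most C(λt+λ²t²)(1+D). Enlarging the constant in Λ finishes the proof. ∎

In each of the next four subsections we show that an algorithm which is successful with the required probability forces λ to exceed a threshold. Choosing λ to be a small constant times that threshold rules out error (λ/4)ln d. The assumption that the budget is small ensures that this choice satisfies λ≥ln d.

Let 𝐏 be the joint law of (w,x) and the transcript, including the algorithm's coins. Let 𝐐 be the corresponding law when every query f is answered by c_f plus noise. Under 𝐐 the transcript is independent of x, so

$$\mathbf Q(\text{success})\le d^{-1/4}. \tag{10}$$

We will also use a consequence of data processing. For any two laws M, M′ and any event 𝓔,

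$$\mathrm{KL}(M\|M')\ge M(\mathcal E)\ln\frac1{M'(\mathcal E)}-\ln2. \tag{11}$$

### 6.2 Gaussian noise: Theorems 2(a), 2(b) and 1(b)

Suppose the failure probability is at most β≤1/3. Under 𝐐 it is at least 0.9, so (11) gives

$$\mathrm{KL}(\mathbf Q\|\mathbf P)\ge0.9\ln(1/\beta)-\ln2\ge\tfrac14\ln(1/\beta). \tag{12}$$

By the chain rule, independence under 𝐐, and Lemma 7(ii),

$$\mathrm{KL}(\mathbf Q\|\mathbf P)=\mathbb E_{\mathbf Q}\sum_i\frac{\|f_i(x)-c_{f_i}\|_2^2}{2\sigma_i^2}\le2\rho\Lambda^2.$$

Therefore

$$2\rho\Lambda^2\ge\tfrac14\ln(1/\beta). \tag{13}$$

This proves the lower bounds in Theorem 2(a) and 2(b). Here and in Section 6.4, the bound on expected error follows by Markov's inequality.

For Theorem 1(b), take the exponential mechanism with scores εu_y, and put λ=8/ε. By (1), a simulator within distance β fails with probability at most β+1/d≤1/3. Then (13) gives ρ=Ω(ε² log min{d,1/β}). ∎

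### 6.3 Rounds: Theorem 2(c)

The queries of one round can be rescaled and stacked into a single vector query of the same total cost. So assume that round j has one query f_j, of scale σ_j. Put

$$\Delta_j=\|f_j(x)-c_{f_j}\|_2/\sigma_j,\qquad \kappa=\Lambda\sqrt{2\rho}.$$

Lemma 7(ii) gives 𝐐(Δ_j>κt)≤2e^{−t}.

Let ℓ_j be the log-likelihood ratio of 𝐏 to 𝐐 on (w,x), the coins and the first j answers. Then ℓ₀=0. Under 𝐏,

$$\ell_j-\ell_{j-1}=\Delta_j^2/2+\Delta_jN_j\le\Delta_j^2+N_j^2/2,$$

where N_j is standard normal.

The quantity Δ_j is determined before answer j. So a change of measure gives, for any B≥2,

$$\mathbf P(\ell_{j-1}\le B,\ \Delta_j>2\kappa B)\le e^B\cdot2e^{-2B}=2e^{-B}.$$

Also 𝐏(N_j²/2>B)≤2e^{−B}. With A=1+4κ², it follows that

$$\mathbf P(\ell_{j-1}\le B,\ \ell_j>AB^2)\le4e^{-B}.$$

Set B₀=10 and B_j=AB_{j−1}², so that B_r=10(10A)^{2^r−1}. Summing over rounds gives 𝐏(ℓ_r>B_r)<0.01. By (10),

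$$2/3\le\mathbf P(\text{success})\le0.01+e^{B_r}d^{-1/4}.$$

Hence B_r≥(ln d)/5, which implies A≥(ln d)^{1/(2^r−1)}/500.

Finally, (13) gives κ²≥1/4, so A≤8κ². Therefore λ≥c(ln d)^{1/(2^{r+1}−2)}/√ρ, with c independent of r. ∎

### 6.4 Laplace noise: Theorem 2(d)

Let π_i be the posterior law of (w,x) after i answers, and put D_i=KL(π_i‖μ). Let η_i be the cost of query i.

Two unit Laplace laws at distance z have KL divergence

$$|z|+e^{-|z|}-1\le\min\{|z|,z^2/2\}.$$

Condition on the past. The expected increase of D in step i equals the mutual information between (w,x) and answer i. This is at most the expected divergence of the answer's law from any fixed reference law. Take the reference to be Laplace noise centred at c_{f_i}. Lemma 7(iii) then gives

$$\mathbb E[D_i\mid\text{past}]-D_{i-1}\le\mathbb E_{\pi_{i-1}}H\big(\eta_i(f_i(x)-c_{f_i})\big)\le(e^{\Lambda\eta_i}-1)(1+D_{i-1}).$$

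Thus

$$(1+D_i)\exp\Big(-\Lambda\sum_{j\le i}\eta_j\Big)$$

is a nonnegative supermartingale starting at 1. By optional stopping, the mutual information I between (w,x) and the final transcript satisfies 1+I≤e^{Λη}.

Now apply (11) to the joint law and the product of its marginals. With Lemma 7(i), success probability 2/3 implies

$$I\ge\tfrac16\ln d-\ln2. \tag{14}$$

So Λη≥ln ln d−2, and λ≥c(ln ln d)/η. ∎

### 6.5 Equal Laplace scales: Theorem 2(e)

With k scalar queries of scale σ=k/η, the calculation of Section 6.2 gives KL(𝐐‖𝐏)≤η²Λ²/k. By (12), k≤4η²Λ².

A scalar query on n records takes values in an interval of length at most n. The Laplace law maximizes differential entropy for a given first absolute moment. So each answer carries conditional mutual information at most ln(1+n/σ)≤ln(1+nη). By (14),

$$\tfrac16\ln d-\ln2\le4\eta^2\Lambda^2\ln(1+5\lambda\eta\ln d).$$

This fails for λ=c√(ln d/ln ln d)/η when c is small. ∎

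### 6.6 Larger budgets

The algorithms of [Ste25], [LM26] and this paper work for every neighbour relation. For such algorithms with scalar queries, the lower bounds of Theorem 1(b) and Theorem 2(a)–(d) hold for all parameters up to a small absolute constant.

To see this, take datasets in ℝ^d, with neighbours defined by ‖x−x′‖_∞≤1. Let u_y(x)=x_y and x=w. A sensitivity-1 query f is within 1 of

$$F(x)=\inf_{x'}\big(f(x')+\|x-x'\|_\infty\big).$$

This F is 1-Lipschitz for ℓ_∞, and hence for ℓ₂ and ℓ₁. The proof of Lemma 7 then applies for every λ≥1, with this F, with R≤1, and with c_f=𝔼F. Sections 6.2–6.4 use nothing else about the distribution.

## 7. Limitations

Given the scores, SEARCH with the doubling schedule runs in time polynomial in d, as do the algorithms for Theorem 2(a) and 2(d). The exact correction in Theorem 1 uses the functions m_x and W_x. The model permits this, but we do not claim that they can be evaluated efficiently.

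For the usual record-replacement relation, we have proved the lower bounds only for privacy parameters at most c/log d. This determines the best dependence on d in any guarantee that holds for all budgets. It leaves open whether an algorithm specialized to that relation and to constant budgets can do better.
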